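\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\NRD}{NRD}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{A Kadison--Singer theorem for codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of the Marcus--Spielman--Srivastava theorem for code sparsification. The \emph{erasure score} of a coordinate of a binary linear code is the probability that it belongs to the information set chosen greedily in a random order. If all scores are at most $\delta$, then the coordinates can be partitioned into $\Omega(\eps^2/(\delta\log(1/\eps)))$ \emph{unweighted} $\eps$-sparsifiers. The bound depends on neither the length nor the dimension, and it is optimal up to the factor $\log(1/\eps)$. In particular, every transitive binary linear code can be punctured to constant rate while all relative weights are preserved up to a factor close to $1$.

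We also prove a partition theorem for arbitrary nonlinear codes, with scores controlled by the moonflower bound of Lovett, Meka and Wang. Finally, we show that small erasure scores guarantee thin information sets, whereas many disjoint information sets do not. The latter disproves a conjecture of Oveis Gharan and Sahami.
\end{abstract}

\section{Introduction}

Sparsification asks how much of an object can be discarded while a prescribed family of statistics stays nearly intact. For a code $\calC\subseteq\{0,1\}^n$, the statistics are the Hamming weights. Identify each codeword with its support. A set $T\subseteq[n]$ with weights $\alpha:T\to\rr_{\ge0}$ is an \emph{$\eps$-sparsifier} if $\sum_{i\in c\cap T}\alpha(i)\in(1\pm\eps)|c|$ for all $c\in\calC$.

Khanna, Putterman and Sudan \cite{KPS24} showed that linear codes of dimension $k$ have sparsifiers of size $\tilde O(k/\eps^2)$. Brakensiek and Guruswami \cite{BG25} extended this to all codes, with the non-redundancy $\NRD(\calC)$ in place of the dimension and a loss of $(\log n)^6$. Lovett, Meka and Wang \cite{LMW26} used moonflowers to reduce the dependence on $n$ to essentially one logarithm. For binary linear codes, Basu, Kothari, Meka and Tudose \cite{BKMT26} then obtained the size $O(k/\eps^2)$, building on Reis and Rothvoss \cite{RR26}.

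This history parallels that of spectral sparsification, where sampling bounds with a logarithmic loss were followed by weighted sparsifiers of linear size \cite{BSS12}. The spectral theory has a third step, which dispenses with the weights altogether. It is the solution of the Kadison--Singer problem, which we state in iterated form.

\begin{theorem}[Kadison--Singer \cite{MSS15}]
There is a constant $\kappa>0$ with the following property. Suppose $\sum_ia_ia_i^\top=I$ and $\|a_i\|^2\le\delta$ for all $i$, and let $\eps\in(0,1/2]$. For every power of two $r\le\kappa\eps^2/\delta$, the indices can be partitioned into $r$ sets $T$ with $\|r\sum_{i\in T}a_ia_i^\top-I\|\le\eps$.
\end{theorem}

The hypothesis is local and the conclusion is free of the dimension. The methods above give no such statement for codes. Independent sampling loses a logarithm, and partial coloring leaves uncolored coordinates, which end up with different weights. Oveis Gharan and Sahami \cite{OS25} began the study of unweighted code sparsifiers and proved a one-sided result: some set of $n/2+O(\sqrt{nk})$ coordinates contains at least half of every codeword of a binary linear code. This leaves the following question.
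\[
\begin{array}{c}
\textit{If no single coordinate of a code is important, can the coordinates}\\
\textit{be partitioned into many unweighted sparsifiers?}
\end{array}
\]
We answer it positively, for explicit notions of importance. Throughout, $\eps\in(0,1/2]$, and $\kappa>0$ denotes a sufficiently small absolute constant.

\begin{definition}[Splitting]
An \emph{$(r,\eps)$-splitting} of $\calC$ is a partition $[n]=T_1\cup\dots\cup T_r$ such that
\[
r\,|c\cap T_a|\in(1\pm\eps)|c|\qquad\text{for all }c\in\calC\text{ and }a\in[r].
\]
\end{definition}

\subsection{Linear codes}

Let $\calC$ be a binary linear code of dimension $k$. A set $A\subseteq[n]$ \emph{determines} a coordinate $i$ if every codeword that vanishes on $A$ also vanishes at $i$.

\begin{definition}[Erasure score]
Order $[n]$ uniformly at random. The \emph{erasure score} $\tau_i$ is the probability that the coordinates preceding $i$ do not determine $i$.
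\end{definition}

In any order, the coordinates not determined by their predecessors form an information set. Hence $\sum_i\tau_i=k$, just as leverage scores sum to the rank. The scores can be estimated by sampling and Gaussian elimination.

\begin{theorem}[Kadison--Singer for linear codes]\label{thm:linear}
Let $\calC$ be a binary linear code with $\tau_i\le\delta$ for all $i$. Then $\calC$ has an $(r,\eps)$-splitting for every power of two
\[
r\le\frac{\kappa\,\eps^2}{\delta\log(1/\eps)}.
\]
\end{theorem}

We prove this for all group codes over an alphabet of size $q$, at the cost of a factor $q$ (Theorem~\ref{thm:group}). That version covers linear codes over any fixed field and cuts in hypergraphs of bounded rank.

A code is \emph{transitive} if the coordinate permutations that preserve it act transitively on $[n]$. Cyclic codes, Reed--Muller codes and extended BCH codes are examples. All scores of a transitive linear code equal $k/n$.

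\begin{corollary}[Puncturing transitive codes]\label{cor:translinear}
The coordinates of a transitive binary linear code of dimension $k\ge1$ can be partitioned into unweighted $\eps$-sparsifiers, each of size $O(k\log(1/\eps)/\eps^2)$.
\end{corollary}

Independent sampling cannot achieve this. For a direct sum of $k$ repetition codes, it needs $\Omega(k\log k)$ coordinates just to meet every nonzero codeword with constant probability. The number of parts in Theorem~\ref{thm:linear} is optimal up to the factor $\log(1/\eps)$, which we have not been able to remove.

\begin{lemma}[Limit on the number of parts]\label{lem:lower}
For $N\ge4$, the cut code of the complete graph $K_N$ has all scores equal to $\delta=2/N$. If $\eps\ge N^{-1/2}$, then every $(r,\eps)$-splitting of it has $r=O(\eps^2/\delta)$.
\end{lemma}

\subsection{Arbitrary codes}

Erasures are the wrong test for nonlinear codes. If the codewords are all the supersets of a fixed block, then a sparse random set is likely to meet all of them. Yet there is no $(2,1/2)$-splitting when the block is a small part of $[n]$.

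We use the smooth distributions that appear in \cite{BG25,LMW26} instead. A distribution on subsets of $[n]$ is \emph{$\theta$-smooth} if each coordinate appears with probability at most $\theta$. Let $\calU$ be the family of all unions of codewords, including the empty union.

\begin{definition}[Smoothing scores]
A vector $\eta\in\rr_{\ge0}^n$ is \emph{$\theta$-smoothing} for $\calC$ if the distribution on $\calU$ with probabilities proportional to $e^{-\ip{\eta}{z}}$ is $\theta$-smooth.
\end{definition}

\begin{theorem}[Kadison--Singer for arbitrary codes]\label{thm:general}
Let $\calC\subseteq\{0,1\}^n$ have a $\delta^5$-smoothing vector with all entries at most $\delta$. Then $\calC$ has an $(r,\eps)$-splitting for every power of two $r\le\kappa\eps^2/\delta$.
\end{theorem}

The moonflower bound and Gilmer's entropy lemma show that these scores have a small sum, with the non-redundancy in the role of the rank.

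\begin{lemma}[Total score]\label{lem:total}
Let $\NRD(\calC)=k\ge1$ and $\theta\in(0,1/2]$. Then $\calC$ has a $\theta$-smoothing vector $\eta$ with
\[
\sum_i\eta_i=O\big(k\log(2n/k)\log(1/\theta)\big).
\]
If $\calC$ is transitive, the entries of $\eta$ can be taken equal.
\end{lemma}

\begin{corollary}\label{cor:transgeneral}
The coordinates of a transitive code with $\NRD(\calC)=k\ge1$ can be partitioned into unweighted $\eps$-sparsifiers, each of size $O(k\log^2(2n/k)/\eps^2)$.
\end{corollary}

\subsection{Thin information sets}

A set $B$ is a \emph{hitting set} if it meets every nonzero codeword. For a linear code, this means that $B$ contains an information set. It is \emph{$\gamma$-thin} if $|c\cap B|\le\gamma|c|$ for all $c\in\calC$. Oveis Gharan and Sahami proposed the following extension of Goddyn's thin tree conjecture, which we restate for the complement of their set.

\begin{conjecture}[\cite{OS25}]\label{conj:thin}
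For every $\gamma>0$ there is a $d$ such that every binary linear code with $d$ disjoint hitting sets has a $\gamma$-thin hitting set.
\end{conjecture}

We show that this is false, and that its conclusion holds when the erasure scores are small.

\begin{theorem}[Thin information sets]\label{thm:thin}
\begin{enumerate}
\item[(a)] For every $d\ge1$ and $\gamma<1$, there is a binary linear code with $d$ disjoint information sets and no $\gamma$-thin hitting set.
\item[(b)] A binary linear code with all erasure scores at most $\delta$ has $\Omega(1/\delta)$ disjoint information sets that are $O(\delta)$-thin.
\end{enumerate}
\end{theorem}

\subsection{Proof overview}

The main step is to split a set $S$ of coordinates in two, that is, to find $\chi\in\{\pm1\}^S$ for which $|\ip{\chi}{c}|$ is a small fraction of $|c|$ for every codeword $c$.

\paragraph{Near-invariant distributions.} We start from the signing lemma behind the recent proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL26}, in the form given by Karingula and Lovett \cite{KL26}. Consider the cone
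\[
\calP:=\{x\in\rr^n:\ip{x}{c}\ge0\text{ for all }c\in\calC\}.
\]
By that lemma, it suffices to find a random point of $\calP$ that has small mean and whose law changes little under a unit shift of any one coordinate in $S$. Akbas and Sra \cite{AS26} have applied the signing theorem of \cite{GFL26} to the spectral Kadison--Singer problem. Our task is to construct the required distribution for codes.

\paragraph{Repairs from Gibbs measures.} A Gaussian vector rarely lies in $\calP$, so we repair it. Given $u\in\rr^n$, draw a codeword $Z$ of a linear code with probability proportional to $e^{-\ip{u}{Z}}$, and let $p_j=\Pr[Z_j=1]$. Adding a codeword $c$ to $Z$ preserves the entropy, so it cannot lower the expected energy. This says exactly that
\[
\big(u_j(1-2p_j)\big)_{j\in[n]}\in\calP\qquad\text{for \emph{every} }u\in\rr^n.
\]
The same translation symmetry is used in \cite{OS25,BKMT26}, where it is applied to a minimizer. Using a Gibbs measure makes the repair a smooth function of $u$. For nonlinear codes we replace $Z+c$ by $Z\cup c$ and pay for the lost entropy.

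\paragraph{Choosing the noise.} We need the marginals $p_j$ to be small and insensitive to each $u_i$, although $u$ has entries of both signs. We arrange this by letting $u$ be a noisy observation of a hidden sample from a fixed Gibbs measure. Then $p_j$ is a posterior probability, so its mean is the prior probability. Its derivatives are posterior covariances, and these are small by the standard martingale estimate of stochastic localization \cite{Eld20}. A little extra noise hides the remaining sensitivity. For linear codes, the prior marginals are bounded by erasure probabilities through the random-cluster coupling \cite{ES88}.

\paragraph{Iterating.} The prior depends only on the original code, and not on $S$. We can therefore keep halving without controlling the scores of the punctured codes, and the errors form a geometric series.

\subsection{Organization}
Section~\ref{sec:prelim} collects the tools we use. Section~\ref{sec:signs} constructs signs from a Gibbs measure. Sections~\ref{sec:linear} and~\ref{sec:general} treat linear and arbitrary codes. Section~\ref{sec:lower} contains the lower bounds.

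\subsection{Future directions}
\begin{enumerate}
\item \textbf{The last logarithm.} Does Theorem~\ref{thm:linear} hold for all powers of two $r\le\kappa\eps^2/\delta$?
\item \textbf{Algorithms.} Our splittings are existential. Can one be found in polynomial time from a generator matrix?
\item \textbf{Unequal scores.} We use one sampling rate for all coordinates, so our theorems do not imply the weighted bound of \cite{BKMT26}. Does every linear code have a sparsifier in which each retained coordinate $i$ has weight $1/\min\{1,O(\tau_i/\eps^2)\}$?
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the base-2 logarithm and measure the entropy $H$ in nats. Vectors indexed by a subset of $[n]$ are extended by zeros. A \emph{$t$-random set} contains each coordinate independently with probability $t$.

\subsection{The signing lemma}

\begin{lemma}[{\cite{GFL26,KL26}}]\label{lem:signing}
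Let $X$ be an integrable random vector with values in a Borel set $A\subseteq\rr^d$. Suppose $v_1,\dots,v_m\in\rr^d$ satisfy $\TV(X,X+6v_i)\le1/3$ for all $i$. Then there are signs $\chi_i\in\{\pm1\}$ with
\[
\E X+\sum_i\chi_iv_i\in\conv(A).
\]
\end{lemma}

The statement in \cite{KL26} is for finitely supported $X$. Their proof works in general, and we give it in Appendix~\ref{sec:appendix}.

\subsection{Entropy and moonflowers}

\begin{fact}[Gibbs variational principle]\label{fact:gibbs}
Let $V$ be a finite set and $W:V\to\rr$. Let $Z\in V$ have probabilities proportional to $e^{-W}$. Then every random $Z'\in V$ satisfies $\E W(Z')-\E W(Z)\ge H(Z')-H(Z)$.
\end{fact}

A \emph{$k$-moonflower} consists of $k$ sets, each having an element that lies in none of the others. The non-redundancy $\NRD(\calC)$ is the largest $k$ for which $\calC$ contains one.

\begin{lemma}[Moonflower bound \cite{LMW26}]\label{lem:moon}
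If $\NRD(\calC)=k$, then $|\calU|\le\binom{n+k}{k}$.
\end{lemma}

This is the extremal bound of \cite{LMW26} for sets of size at most $n$, combined with their observation that taking unions creates no larger moonflower.

\begin{lemma}[Entropy lemma, {\cite{Gil22}, \cite[Corollary 4.13]{BG25}, \cite{LMW26}}]\label{lem:gilmer}
Let $\theta\in(0,1/2]$. A $\theta$-smooth distribution on a union-closed family $\calU$ has entropy $O(\theta\log(1/\theta)\log|\calU|)$.
\end{lemma}

\subsection{From halving to splitting}

Fix $K:=10^4$, and put $\sigma_d:=2^{-d/2}\eps/(12K)$ for $d\ge0$.

\begin{lemma}\label{lem:iterate}
Let $r=2^J$ and $S_0\subseteq[n]$. Suppose that for every $d\in[J]$ and $S\subseteq S_0$ there is $\chi\in\{\pm1\}^S$ with
\begin{equation}\label{eq:iterate}
|\ip{\chi}{c}|\le K\sigma_d\Big(|c\cap S|+\frac{(1+d/2)\,2^d}{r}\,|c|\Big)\qquad\text{for all }c\in\calC.
\end{equation}
Then $S_0$ can be partitioned into $r$ sets $T$ with $\big|\,r|c\cap T|-|c\cap S_0|\,\big|\le\eps|c|$ for all $c\in\calC$.
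\end{lemma}

\begin{proof}
Start with the single part $S_0$. For $d=J,J-1,\dots,1$, split every part using \eqref{eq:iterate}. Before step $d$ there are $w=r2^{-d}$ parts. Suppose that each part $S$ satisfies $\big|w|c\cap S|-|c\cap S_0|\big|\le\eps|c|$, so that $w|c\cap S|\le2|c|$. Its two halves satisfy
\[
2w|c\cap S^\pm|=w|c\cap S|\pm w\ip{\chi}{c}.
\]
Hence step $d$ adds at most $K\sigma_d(3+d/2)|c|$ to the error. Since $\sum_{d\ge1}(3+d/2)2^{-d/2}<12$, the accumulated error never exceeds $\eps|c|$.
\end{proof}

\section{Signs from Gibbs measures}\label{sec:signs}

In this section we fix a code $\calC\subseteq\{0,1\}^n$ and nonempty sets $S\subseteq R\subseteq[n]$. Noise is placed on $R$, and signs are chosen on $S$.

\subsection{Stable repairs}

\begin{lemma}[Signs from a stable repair]\label{lem:repair}
Let $b\in\rr^n$ and $\omega\in\rr_{>0}^R$. Let $Y\in\rr^R$ have a $C^1$ density $f$, and let $G:\rr^R\to\rr^R$ be $C^1$, with $Y$ and $G(Y)$ integrable. Suppose that $b+y+G(y)\in\calP$ for all $y\in\rr^R$, and that for every $i\in S$,
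\[
\int|\partial_if|+\pi\Big(\E\sum_{j\in R}\frac{(\partial_iG_j(Y))^2}{\omega_j^2}\Big)^{1/2}\le L.
\]
Then there is $\chi\in\{\pm1\}^S$ with $|\ip{\chi}{c}|\le18L\,\ip{b+\E Y+\E G(Y)+\omega}{c}$ for all $c\in\calC$.
\end{lemma}

\begin{proof}
As in the Fisher information arguments for the Koml\'os problem (see \cite{GFL26,KL26}), we use noise that vanishes smoothly at the ends of an interval. Let $\phi(x)=\cos^2(\pi x/2)$ on $[-1,1]$ and $\phi=0$ elsewhere. This is a $C^1$ density. If $\xi\sim\phi$, then $\xi$ and $(\phi'/\phi)(\xi)$ have mean zero, and the latter has variance $\pi^2$.

Take independent $\xi_j\sim\phi$ for $j\in R$, independent of $Y$, and set
\[
F_j:=G_j(Y)+\omega_j(1+\xi_j),\qquad X:=b+Y+F.
\]
Since $F\ge G(Y)$ coordinatewise, $X\in\calP$. The pair $(Y,F)$ has density
\[
g(y,z)=f(y)\prod_{j\in R}\frac1{\omega_j}\,\phi\Big(\frac{z_j-G_j(y)}{\omega_j}-1\Big).
\]
For $i\in S$, the product rule gives
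\[
\int|\partial_{y_i}g|\le\int|\partial_if|+\E\Big|\sum_{j\in R}\frac{\partial_iG_j(Y)}{\omega_j}\cdot\frac{\phi'}{\phi}(\xi_j)\Big|\le L.
\]
The last step is Cauchy--Schwarz, as the summands are independent and centered given $Y$. Therefore, for every real $t$,
\[
\TV(X,X+te_i)\le\TV\big((Y,F),(Y+te_i,F)\big)\le|t|L/2.
\]

Let $X'$ be an independent copy of $X$, and put $t=1/(18L)$ and $v_i=t(e_i,-e_i)$ for $i\in S$. Shifting $(X,X')$ by $6v_i$ changes its law by at most $6tL=1/3$ in total variation. Lemma~\ref{lem:signing}, applied to the convex set $\calP\times\calP$, gives $\chi$ with both $\E X+t\chi$ and $\E X-t\chi$ in $\calP$. That is, $t|\ip{\chi}{c}|\le\ip{\E X}{c}$ for all $c\in\calC$.
\end{proof}

\subsection{The random field}

Let $\mu$ be any distribution on $\{0,1\}^n$. For $y\in\rr^R$, define
\[
\mu_y(z)\propto\mu(z)e^{-\ip{y}{z}},\qquad p_j(y):=\mu_y(z_j=1).
\]
For $i,j\in R$ we have $\partial_ip_j=\partial_jp_i$, since both equal minus the covariance of $z_i$ and $z_j$ under $\mu_y$.

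\begin{lemma}[A field with stable marginals]\label{lem:field}
Let $s\in(0,1]^R$, and suppose $\mu(z_i=1)\le\theta$ for all $i\in R$. There is a random $Y\in\rr^R$ with a smooth density $f$ such that, for every $i\in R$:
\begin{enumerate}
\item[(a)] $\int|\partial_if|\le s_i^{-1/2}$, $\ \E Y_i\le s_i$ and $\E Y_i^2\le3s_i$;
\item[(b)] $\E\,p_i(Y)\le\theta$;
\item[(c)] $\E\sum_{j\in R}s_j\,(\partial_ip_j(Y))^2\le\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $Z\sim\mu$, and let $B_j$ be independent standard Brownian motions. Define
\[
Y_j(t):=ts_j\big(\tfrac12-Z_j\big)+\sqrt{s_j}\,B_j(t)\qquad(j\in R).
\]
Let $Y:=Y(T)$, where $T$ is independent and uniform on $[1,2]$. Given $Z$ and $T$, the coordinates of $Y$ are independent Gaussians. The $i$th has variance in $[s_i,2s_i]$ and mean of absolute value at most $s_i$. Averaging gives (a).

By Girsanov's formula, the likelihood of the path up to time $t$ given $Z=z$ is proportional to
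\[
\exp\Big(\sum_{j\in R}\big(\tfrac12-z_j\big)Y_j(t)-\tfrac t2\sum_{j\in R}s_j\big(\tfrac12-z_j\big)^2\Big).
\]
The second sum does not depend on $z$. So the posterior law of $Z$ is $\mu_{Y(t)}$, and $M_t:=p_i(Y(t))$ is a martingale with values in $[0,1]$ and mean $\mu(z_i=1)$. This gives (b).

By It\^o's formula, the quadratic variation of $M$ grows at rate $\sum_js_j(\partial_jp_i(Y(t)))^2$. Hence the left side of (c) equals $\E M_2^2-\E M_1^2\le\E M_2\le\theta$.
\end{proof}

\subsection{The halving step}

\begin{proposition}\label{prop:core}
Let $s\in(0,1]^R$ satisfy $s_i=\sigma^2$ for $i\in S$, where $\sigma>0$, and put $s_*=\min_{j\in R}s_j$. Let $\Lambda\ge1$ and $b\in\rr^n$. Suppose that $\mu(z_j=1)\le s_*^3/\Lambda^2$ for all $j\in R$, and that
\begin{equation}\label{eq:core}
\ip{b}{c}+\sum_{j\in c\cap R}\big(y_j+y_j^2+\Lambda p_j(y)\big)\ge0\qquad\text{for all }y\in\rr^R,\ c\in\calC.
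\end{equation}
Then there is $\chi\in\{\pm1\}^S$ with
\[
|\ip{\chi}{c}|\le\frac{324}{\sigma}\Big(\ip{b}{c}+6\sum_{j\in c\cap R}s_j\Big)\qquad\text{for all }c\in\calC.
\]
\end{proposition}

\begin{proof}
Take $Y$ from Lemma~\ref{lem:field} with $\theta=s_*^3/\Lambda^2$. We apply Lemma~\ref{lem:repair} with $G_j(y)=y_j^2+\Lambda p_j(y)$ and $\omega=s$. Its first hypothesis is \eqref{eq:core}. For $i\in S$ we have $\partial_iG_j=2y_i\mathbf 1[i=j]+\Lambda\,\partial_ip_j$, so
\[
\E\sum_{j\in R}\frac{(\partial_iG_j(Y))^2}{s_j^2}
\le\frac{8\,\E Y_i^2}{\sigma^4}+\frac{2\Lambda^2}{s_*^3}\,\E\sum_{j\in R}s_j(\partial_ip_j(Y))^2
\le\frac{24}{\sigma^2}+2\le\frac{26}{\sigma^2}.
\]
As $1+\pi\sqrt{26}<18$, we may take $L=18/\sigma$. Finally, for $j\in R$,
\[
\E Y_j+\E G_j(Y)+\omega_j\le s_j+3s_j+\Lambda\theta+s_j\le6s_j.\qedhere
\]
\end{proof}

\section{Splitting linear codes}\label{sec:linear}

We work with a \emph{group code}, meaning a subgroup $\calC$ of $\Gamma^n$ for a finite group $\Gamma$ of order $q$. We write the group additively, but it need not be abelian. Erasure scores are defined as before. The notation $|c|$, $c\cap S$ and $\ip{x}{c}$ refers to $\supp(c)=\{j:c_j\ne0\}$, and we apply the earlier sections to the family of supports.

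For example, the cuts of a $\rho$-uniform hypergraph are the supports of a group code over $\mathbb F_2^{\rho-1}$. Given a vertex labeling $x$, the edge $\{v_1,\dots,v_\rho\}$ carries the symbol $(x_{v_1}+x_{v_2},\dots,x_{v_1}+x_{v_\rho})$.

\begin{theorem}[Theorem~\ref{thm:linear}, general form]\label{thm:group}
Let $\calC\le\Gamma^n$, and let $S_0$ be a set of coordinates with erasure scores at most $\delta$. For every power of two $r\le\kappa\eps^2/(q\delta\log(1/\eps))$, there is a partition of $S_0$ into $r$ sets $T$ with
\[
\big|\,r|c\cap T|-|c\cap S_0|\,\big|\le\eps|c|\qquad\text{for all }c\in\calC.
\]
\end{theorem}

\subsection{From erasures to Gibbs marginals}

\begin{lemma}\label{lem:marginal}
Let $\tau_i\le\delta$, let $\ell\ge1$ be an integer, and suppose $\eta:=4q\ell\delta\le1$. If $Z\in\calC$ has probabilities proportional to $e^{-\eta|z|}$, then $\Pr[Z_i\ne0]\le2^{-\ell}$.
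\end{lemma}

\begin{proof}
Let $h(t)$ be the probability that a $t$-random set does not determine $i$. This function is nonincreasing. Generate the random order by independent uniform arrival times in $[0,1]$. If $i$ arrives at time $t$, its predecessors form a $t$-random set with $i$ removed. Thus $\tau_i\ge\int_0^1h$, and so $h(2\delta)\le1/2$. A union of $\ell$ independent $2\delta$-random sets has density at most $2\ell\delta$, and it determines $i$ if one of them does. Hence $h(2\ell\delta)\le2^{-\ell}$.

Put $\alpha=1-e^{-\eta}\ge\eta/2$. Given $Z$, form a set $A$ by including each $j\notin\supp(Z)$ independently with probability $\alpha$. For a codeword $z$ vanishing on $A_0$,
\[
\Pr[Z=z,\ A=A_0]\ \propto\ e^{-\eta|z|}\alpha^{|A_0|}(1-\alpha)^{n-|z|-|A_0|}=\alpha^{|A_0|}(1-\alpha)^{n-|A_0|}.
\]
So $\Pr[A=A_0]$ is proportional to $\alpha^{|A_0|}(1-\alpha)^{n-|A_0|}$ times the order of the subgroup of codewords vanishing on $A_0$. Adding one coordinate to $A_0$ divides this order by at most $q$. Therefore, conditioned on all other coordinates, $j$ lies in $A$ with probability at least
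\[
\frac{\alpha}{\alpha+q(1-\alpha)}\ge\frac\alpha q\ge2\ell\delta.
\]
Revealing the coordinates one at a time shows that $A$ stochastically dominates a $2\ell\delta$-random set. If $Z_i\ne0$, then $Z$ witnesses that $A$ does not determine $i$. Thus $\Pr[Z_i\ne0]\le h(2\ell\delta)\le2^{-\ell}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:group}}

\begin{lemma}[Halving a group code]\label{lem:halvegroup}
Let $S$ be a set of coordinates with erasure scores at most $\delta$, and let $\sigma\in(0,1/2]$. There is $\chi\in\{\pm1\}^S$ with
\[
|\ip{\chi}{c}|\le K\Big(\sigma|c\cap S|+\frac{q\delta\log(1/\sigma)}{\sigma}\,|c|\Big)\qquad\text{for all }c\in\calC.
\]
\end{lemma}

\begin{proof}
Put $\ell=\lceil6\log(1/\sigma)\rceil$ and $\eta=4q\ell\delta\le28q\delta\log(1/\sigma)$. If $S=\emptyset$ or $\eta>1$, any signs work. Otherwise, let $\mu$ be the law of the support of the random codeword in Lemma~\ref{lem:marginal}. Then $\mu(z_j=1)\le\sigma^6$ for $j\in S$.

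We verify \eqref{eq:core} with $R=S$, $\Lambda=1$ and $b=\eta\mathbf 1$. Fix $y\in\rr^S$ and $c\in\calC$. Put $u=\eta\mathbf 1+y$, and draw $Z\in\calC$ with probabilities proportional to $e^{-\ip{u}{z}}$. Its support has law $\mu_y$. The codeword $Z+c$ has the same entropy as $Z$, so Fact~\ref{fact:gibbs} gives
\[
\sum_{j\in\supp(c)}u_j(1-a_j)\ge0,\qquad\text{where }a_j:=\Pr[Z_j\ne0]+\Pr[Z_j+c_j=0].
\]
For $j\in\supp(c)$ we have $0\le a_j\le2p_j(y)$. If $j\notin S$, the $j$th term is at most $\eta$. If $j\in S$, it is at most
\[
\eta+y_j+2|y_j|p_j(y)\le\eta+y_j+y_j^2+p_j(y).
\]
This proves \eqref{eq:core}. Proposition~\ref{prop:core} with $s_j=\sigma^2$ now gives
\[
|\ip{\chi}{c}|\le324\big(\eta|c|/\sigma+6\sigma|c\cap S|\big),
\]
and $324\cdot28\le K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
For small enough $\kappa$, the bound on $r$ implies $rq\delta\log(1/\sigma_0)\le\sigma_0^2$. Also $\log(1/\sigma_d)\le(1+d/2)\log(1/\sigma_0)$ and $\sigma_0^2=2^d\sigma_d^2$. Hence
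\[
\frac{q\delta\log(1/\sigma_d)}{\sigma_d}\le\sigma_d\cdot\frac{(1+d/2)\,2^d}{r}.
\]
So Lemma~\ref{lem:halvegroup} with $\sigma=\sigma_d$ gives \eqref{eq:iterate}, and Lemma~\ref{lem:iterate} finishes the proof.
\end{proof}

Theorem~\ref{thm:linear} is the case $q=2$ and $S_0=[n]$, after halving $\kappa$.

\begin{proof}[Proof of Corollary~\ref{cor:translinear}]
Apply Theorem~\ref{thm:linear} with $\delta=k/n$ and the largest admissible $r$. If no $r$ is admissible, take $r=1$. By transitivity, the average of the images of a nonzero codeword under the symmetries is a positive multiple of $\mathbf 1$. Averaging the splitting inequality over these images shows that every part has size at most $(1+\eps)n/r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}(b)]
Take $\eps=1/2$ and choose $r=\Omega(1/\delta)$ as in the previous proof. Every part meets every nonzero codeword, so it contains an information set. Every part is also $3/(2r)$-thin.
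\end{proof}

\section{Splitting arbitrary codes}\label{sec:general}

\subsection{Proof of Theorem~\ref{thm:general}}

\begin{lemma}[Halving an arbitrary code]\label{lem:halvegeneral}
Let $\eta\in[0,\delta]^n$ be $\delta^5$-smoothing for $\calC$, and let $0<\sqrt\delta\le\sigma\le1$. For every $S\subseteq[n]$ there is $\chi\in\{\pm1\}^S$ with
\[
|\ip{\chi}{c}|\le K\Big(\sigma|c\cap S|+\frac\delta\sigma\,|c|\Big)\qquad\text{for all }c\in\calC.
\]
\end{lemma}

\begin{proof}
Let $\mu(z)\propto e^{-\ip{\eta}{z}}$ on $\calU$, and take $R=[n]$. Fix $y\in\rr^n$ and $c\in\calC$. Let $Z\sim\mu_y$, and write $p_j=p_j(y)$. The set $Z\cup c$ lies in $\calU$, and $Z$ can be recovered from $Z\cup c$ and $Z\cap c$. By Fact~\ref{fact:gibbs} and subadditivity of entropy,
\[
\sum_{j\in c}(\eta_j+y_j)(1-p_j)\ge H(Z\cup c)-H(Z)\ge-\sum_{j\in c}H(Z_j).
\]
We bound the terms on both sides. First,
\[
(\eta_j+y_j)(1-p_j)\le\delta+y_j+y_j^2+p_j.
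\]
Second, the concave function $p\ln(e/p)$ lies below its tangent at $p=\delta$, so
\[
H(Z_j)\le p_j\ln(e/p_j)\le\delta+p_j\ln(1/\delta).
\]
Thus \eqref{eq:core} holds with $b=2\delta\mathbf 1$ and $\Lambda=1+\ln(1/\delta)\le1/\delta$.

Set $s_j=\sigma^2$ on $S$ and $s_j=\delta$ elsewhere. Then $s_*\ge\delta$, so the marginals of $\mu$ are at most $\delta^5\le s_*^3/\Lambda^2$. Proposition~\ref{prop:core} gives
\[
|\ip{\chi}{c}|\le\frac{324}{\sigma}\big(8\delta|c|+6\sigma^2|c\cap S|\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Write $r=2^J$. For small enough $\kappa$ we have $r\delta\le\sigma_0^2$. For $d\in[J]$, this gives $\delta\le2^d\sigma_d^2/r\le\sigma_d^2$. So Lemma~\ref{lem:halvegeneral} applies with $\sigma=\sigma_d$ and yields \eqref{eq:iterate}. Now apply Lemma~\ref{lem:iterate} with $S_0=[n]$.
\end{proof}

\subsection{The total score}

\begin{proof}[Proof of Lemma~\ref{lem:total}]
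Let $\Phi(\eta)=\ln\sum_{z\in\calU}e^{-\ip{\eta}{z}}$. This function is convex, and it is nonnegative because $\emptyset\in\calU$. Hence $\Phi(\eta)+\theta\sum_j\eta_j$ attains its minimum over $\rr_{\ge0}^n$. Let $\eta$ be a minimizer, and draw $Z\in\calU$ with probabilities proportional to $e^{-\ip{\eta}{z}}$.

The optimality conditions say that $\Pr[j\in Z]\le\theta$, with equality whenever $\eta_j>0$. So $\eta$ is $\theta$-smoothing, and
\[
\theta\sum_j\eta_j=\E\ip{\eta}{Z}=H(Z)-\Phi(\eta)\le H(Z).
\]
By Lemmas~\ref{lem:moon} and~\ref{lem:gilmer}, $H(Z)=O(\theta\log(1/\theta)\cdot k\log(2n/k))$, which proves the bound.

The set of minimizers is convex and invariant under the symmetries of $\calC$. If $\calC$ is transitive, averaging over the symmetries gives a constant minimizer.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transgeneral}]
Apply Lemma~\ref{lem:total} with $\theta=(k/2n)^5$. The resulting constant vector has entries at most $\delta:=A(k/n)\log^2(2n/k)$, for an absolute constant $A\ge1$. Moreover $\theta\le\delta^5$. Apply Theorem~\ref{thm:general} with the largest admissible $r$, or take $r=1$ if there is none. The parts have size at most $(1+\eps)n/r$, as in the proof of Corollary~\ref{cor:translinear}.
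\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{Disjoint information sets do not suffice}

\begin{proof}[Proof of Theorem~\ref{thm:thin}(a)]
Choose $m$ with $m/(m+d)>\gamma$, and let $A=[m]\times[d]$. For each $T\subseteq A$, add a new block $P_T=\{T\}\times[d]$ of $d$ coordinates. Let $\calC$ be spanned over $\mathbb F_2$ by the rows $\{j\}\times[d]$ for $j\in[m]$ and by the sets $T\cup P_T$ for $T\subseteq A$.

For $a\in[d]$, let $I_a$ consist of all coordinates with second entry $a$. Consider a sum of generators that vanishes on $I_a$. It uses no generator $T\cup P_T$, since it vanishes at $(T,a)$. It then uses no row, since it vanishes at $(j,a)$. As $|I_a|$ equals the number of generators, $I_1,\dots,I_d$ are disjoint information sets.

Now let $B$ be a hitting set, and put $T=B\cap A$. Since $B$ meets every row, $|T|\ge m$. The codeword $c=T\cup P_T$ satisfies
\[
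\frac{|c\cap B|}{|c|}\ge\frac{|T|}{|T|+d}>\gamma.\qedhere
\]
\end{proof}

\subsection{The number of parts}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
The cut code of $K_N$ is transitive, with length $\binom N2$ and dimension $N-1$. So its scores equal $2/N$. Let the graph $D$ be one part of an $(r,\eps)$-splitting. The singleton cuts show that its degrees satisfy $d_v\ge(N-1)/(2r)$, and in particular $d_v\ge1$.

We use a standard majority argument. Let $x_v$ independently equal $0$, $1$, $-1$ with probabilities $\frac12,\frac14,\frac14$. Let $m_v$ be the sum of $x_u$ over the neighbors $u$ of $v$ in $D$. If $x_v=0$, choose $y_v\in\{\pm1\}$ with $y_vm_v=|m_v|$. Otherwise, put $y_v=0$.

The sign vectors $x-y$ and $x+y$ define two cuts. Their sizes differ by $\sum_{v:x_v=0}|m_v|$ in $D$, and by $(\sum_ux_u)(\sum_vy_v)$ in $K_N$. A cut of $K_N$ has at most $N^2/4$ edges, so
\[
r\sum_{v:\,x_v=0}|m_v|\le N\Big|\sum_ux_u\Big|+\frac{\eps N^2}{2}.
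\]
We have $\E m_v^2=d_v/2$ and $\E m_v^4\le5(d_v/2)^2$, so H\"older's inequality gives $\E|m_v|\ge\sqrt{d_v/10}$. Also $m_v$ is independent of $x_v$. Taking expectations,
\[
\frac N2\sqrt{\frac{r(N-1)}{20}}\le N^{3/2}+\frac{\eps N^2}{2}\le\frac32\,\eps N^2.
\]
Therefore $r\le360\,\eps^2N$.
\end{proof}

\appendix

\section{Proof of the signing lemma}\label{sec:appendix}

The following argument is that of Karingula and Lovett \cite{KL26}, written for general distributions.

\begin{proof}[Proof of Lemma~\ref{lem:signing}]
We induct on $m$, for all dimensions at once. The case $m=0$ is the fact that $\E X\in\conv(A)$.

Let $v=3v_m$, and let $P_+$ and $P_-$ be the laws of $X+v$ and $X-v$. Write $\vee$ and $\wedge$ for the maximum and minimum of measures. Define a measure $Q$ on $\rr^d\times\{0,1\}$ by placing $\frac12(P_+\vee P_-)$ on level $0$ and $\frac12(P_+\wedge P_-)$ on level $1$. The two levels add up to $\frac12(P_++P_-)$. So $Q$ is a probability measure with mean $(\E X,\beta)$, where
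\[
\beta=\tfrac12\big(1-\TV(P_+,P_-)\big)\ge\tfrac13.
\]
Level $0$ is concentrated on $A_0=(A+v)\cup(A-v)$, and level $1$ on $A_1=(A+v)\cap(A-v)$.

For real numbers,
\[
|a\vee b-a'\vee b'|+|a\wedge b-a'\wedge b'|\le|a-a'|+|b-b'|.
\]
Apply this to the densities of $P_\pm$ and of their translates by $6v_i$, with respect to a common dominating measure. It shows that shifting $Q$ by $(6v_i,0)$ changes it by at most $1/3$ in total variation. By induction there are signs $\chi_1,\dots,\chi_{m-1}$ such that, for $z=\E X+\sum_{i<m}\chi_iv_i$, the point $(z,\beta)$ is a convex combination of points of $A_0\times\{0\}$ and $A_1\times\{1\}$. The points on level $1$ have total weight $\beta$.

Move each point on level $0$ into $A$ by adding $v$ or $-v$. This moves the average by $av$ for some $|a|\le2/3$. Each point $x$ on level $1$ has $x+tv\in\conv(A)$ for all $|t|\le1$. Using these points, we can move the average by a further $bv$ for any $|b|\le1/3$. Let $\chi_m$ be the sign of $a$, with $\chi_m=1$ if $a=0$, and take $b=\chi_m/3-a$. Then $z+\chi_mv_m=z+(a+b)v\in\conv(A)$.
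\end{proof}

\end{document}
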